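\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eref}[1]{(\ref{e.#1})}
\newcommand{\real}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}^{N-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\textup{Id}}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\one}{{\bf 1}}
\numberwithin{equation}{section}

\begin{document}
\title[Linear Stability of the Semilinear Serrin Problem]{Linear Stability of Serrin's Problem for General Nonlinearities and General Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the quantitative stability of Serrin's symmetry theorem for $-\Delta u=f(u)$ with an arbitrary Lipschitz nonlinearity. We prove that the distance in measure from the domain to a finite union of balls, and from $u$ to a sum of radial solutions, is at most a constant times
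\[ \big\||Du|^2-1\big\|_{L^1(\partial\Omega)}. \]
The linear order is optimal. The constant depends only on the dimension and on bounds for $|\Omega|$ and $f$, and not on the regularity, connectedness or diameter of $\Omega$. The estimates previously known for general $f$ were of logarithmic or H\"older order, for uniformly smooth domains, and in terms of a Lipschitz norm of $|Du|$. We apply the result to the contact angle motion of a drop under gravity.
\end{abstract}

\section{Introduction}
We consider positive solutions of the following Dirichlet problem in a bounded open set $\Omega\subset\real^N$, $N\geq2$,
\begin{equation}\label{e.D}\tag{D}
\left\{
\begin{array}{lll}
-\Delta u=f(u),\quad u>0 & \hbox{ in } & \Omega, \vspace{1.5mm}\\
u=0 & \hbox{ on } & \partial\Omega.
\end{array}\right.
\end{equation}
Serrin \cite{Serrin} proved that if $\Omega$ is smooth and connected and $|Du|=1$ on $\partial\Omega$, then $\Omega$ is a ball and $u$ is radial. His theorem needs no sign or structure condition on $f$. We want to estimate how far $\Omega$ can be from this conclusion in terms of the deficit
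\[ \delta=\int_{\partial\Omega}\big||Du|^2-1\big|\,d\sigma. \]

One motivation is the quasi-static motion of a liquid drop on a plane, which goes back to Greenspan \cite{Greenspan}. With gravity of strength $\kappa\geq 0$ the height $u$ and the wetted set $\Omega_t$ solve
\begin{equation}\label{e.P}\tag{P}
\left\{
\begin{array}{lll}
-\Delta u+\kappa u=\lambda(t) & \hbox{ in } & \Omega_t, \vspace{1.5mm}\\
u=0,\quad \mathcal V_n=|Du|^2-1 & \hbox{ on } & \partial\Omega_t.
\end{array}\right.
\end{equation}
Here $\mathcal V_n$ is the outward normal velocity and $\lambda(t)$ is determined by $\int u\,dx=\Vol$. The energy $\mathcal J=\int(|Du|^2+\kappa u^2)\,dx+|\Omega_t|$ satisfies
\begin{equation}\label{e.diss}
\frac{d}{dt}\mathcal J=-\int_{\partial\Omega_t}(|Du|^2-1)^2\,d\sigma .
\end{equation}
For $\kappa=0$, Feldman \cite{Feldman} proposed to study the long time behavior by combining \eref{diss} with a stability estimate for Serrin's problem. He asked for an estimate whose constant involves only quantities controlled by the flow. The energy controls $|\Omega_t|$ and $\lambda(t)$, but it gives no regularity of $\partial\Omega_t$ and does not keep the drop in one piece. Moreover, once $\kappa>0$ the function $f$ is not constant, and the integral identities used in \cite{Feldman} no longer apply.

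In this paper we prove an estimate of this kind, with the optimal order, for every Lipschitz $f$.

\subsection{Stability results for the Serrin problem}
We begin with the earlier work, which has followed two methods.

The first is Serrin's method of moving planes, which applies to general $f$. Aftalion, Busca and Reichel \cite{ABR} used it to trap $\partial\Omega$ between concentric spheres of radii $r<R$ with
\[ R-r\leq C\big|\log\||Du|-1\|_{C^1(\partial\Omega)}\big|^{-1/N}. \]
Ciraolo, Magnanini and Vespri \cite{CMV} improved this to a power of the Lipschitz seminorm of $|Du|$ on $\partial\Omega$. In both results the constants depend on the $C^{2,\tau}$ regularity of $\Omega$.

The second method starts from Weinberger's proof \cite{Weinberger} for constant $f$, and uses integral identities. Brandolini, Nitsch, Salani and Trombetti \cite{BNST} showed that if $|Du|\leq1+\e$ on $\partial\Omega$ and $|Du|-1$ is of size $\e$ in $L^1$, then $\Omega$ is within a small power of $\e$ of a union of balls. Feldman \cite{Feldman} obtained a linear estimate in terms of $\||Du|^2-1\|_{L^2(\partial\Omega)}$ for John domains with a uniform interior ball condition. Magnanini and Poggesi \cite{MP} obtained nearly optimal bounds on $R-r$ in uniformly regular domains. Still for constant $f$, Gilsbach and Onodera \cite{GO} proved linear estimates in H\"older norms near the ball. See \cite{LXY,ZZ} for recent variants under convexity assumptions. Unions of balls appear in the same way for almost constant mean curvature hypersurfaces \cite{CM,JN}.

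For general $f$ we know of no earlier estimate in terms of an integral norm of $|Du|^2-1$, and of no description of the limiting shapes when several balls can form.

Our assumptions are the following, for a given $M>0$.
\begin{enumerate}[(a)]
\item $\Omega$ is bounded with $C^2$ boundary, and $u\in C^2(\overline\Omega)$ solves \eref{D}.\label{a}
\item $|\Omega|\leq M$.\label{b}
\item $f:\real\to\real$ is Lipschitz, with $|f|\leq M$ and $|f'|\leq M$.\label{c}
\end{enumerate}
Assumption \eqref{a} is only qualitative. Any locally Lipschitz $f$ satisfies \eqref{c} after truncation outside the range of $u$. We always extend $u$ by zero.

A \emph{bubble} is a function $V$ which vanishes outside a ball $B=B_R(x_0)$, solves \eref{D} in $B$, and has there the form $U(|x-x_0|)$ with $U'<0$ on $(0,R]$. Its \emph{slope} is $\alpha=-U'(R)$.

\begin{theorem}\label{thm: main}
Suppose that \eqref{a}, \eqref{b} and \eqref{c} hold. Then there are $k\leq C$ bubbles $V_i$, on balls $B_i$ and with slopes $\alpha_i$, such that
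\begin{multline}\label{e.main}
\Big\|\one_\Omega-\sum_i\one_{B_i}\Big\|_{L^1}+\Big\|u-\sum_iV_i\Big\|_{L^1}+\Big\|Du-\sum_iDV_i\Big\|_{L^2}^2+\sum_i|\alpha_i-1|\\
\leq C\int_{\partial\Omega}\big||Du|^2-1\big|\,d\sigma .
\end{multline}
The constant $C$ depends only on $N$ and $M$.
\end{theorem}

Ellipsoids of small eccentricity, with $f$ constant, show that the order is optimal. The number $k$ may be zero, and the bubbles may have different sizes. The balls may overlap, but only in a set of measure at most $C\delta$. Since the slopes may differ slightly from $1$, we need no uniqueness or non-degeneracy of radial solutions. We will see that $\sigma(\partial\Omega)\leq M^2+\delta$, so \eref{main} also holds with $\||Du|^2-1\|_{L^2(\partial\Omega)}$ on the right. The constant comes from a compactness argument and is not explicit.

In the setting of \cite{ABR,CMV} the theorem gives linear order, in a weaker norm.

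\begin{corollary}\label{cor: uniform}
Suppose in addition that $\Omega$ is connected, and that in each ball of radius $1/M$ centered on $\partial\Omega$ it is the epigraph of a function with $C^{2,\tau}$ norm at most $M$, where $0<\tau<1$. Then there are concentric balls with $B_r\subset\Omega\subset B_R$ and
\[ R-r\leq C(N,M,\tau)\,\big\||Du|-1\big\|_{L^\infty(\partial\Omega)}. \]
\end{corollary}

An outline of the proof of Theorem~\ref{thm: main} is at the start of Section~\ref{sec: stability}.

\subsection{Long time behavior of drops under gravity}
Fix $\kappa>0$. For each $k\geq1$ there is a unique radius $r_k$ such that $k$ disjoint balls of radius $r_k$ are a steady state of \eref{P}, see Appendix~\ref{sec: computations}. Define
\[ d(\Omega)=\inf\Big\{\Big\|\one_\Omega-\sum_{i=1}^k\one_{B_{r_k}(x_i)}\Big\|_{L^1}:\ k\geq1,\ x_i\in\real^N\Big\}. \]

\begin{theorem}\label{thm: dynamic}
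Let $\Omega_t$ be a smooth solution of \eref{P} for all $t\geq0$. Then
\[ \int_0^\infty d(\Omega_t)^2\,dt\leq C(N,\kappa,\Vol,\mathcal J(\Omega_0)), \]
and $d(\Omega_t)=O(t^{-1/2})$ as $t\to\infty$.
\end{theorem}

The existence of the smooth solution is assumed. No bound on its regularity or diameter is required as $t\to\infty$. We do not claim that the rate is optimal.

\subsection{Notation}
Constants $C,c>0$ may change from line to line. Unless stated otherwise they depend only on $N$ and $M$. We write $\sigma$ for surface measure, $\nu$ for the outer normal, $\theta=|Du|$ on $\partial\Omega$, and $F(s)=\int_0^sf$. Polar coordinates are $x=r\omega$ with $\omega\in\sph$.

\section{Stability result without boundary regularity}\label{sec: stability}
The proof is by contradiction and has two stages. First we show that $\delta\to0$ forces convergence to a sum of bubbles. Moving planes are not suitable for this, because the position where a plane stops is decided by arbitrarily small features of $\partial\Omega$. We use instead an infinitesimal form of Brock's continuous Steiner symmetrization \cite{Brock1}, which he applied to overdetermined problems in \cite{Brock2}. The pairwise computation with intervals is in the manner of Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}.

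In the second stage we divide the error by its size $\eta$ and obtain a solution of the linearized equation in each ball. The difficulty is to recover the boundary condition. The boundary of $\Omega$ is not a graph over the spheres, and a neck between two balls can act on each of them as a point force of order $\eta$. The main observation is that all such forces have one sign. If $\Theta$ gives the gradient of a bubble as a function of its height, then
\[ -x\cdot Du-|x|\,\Theta(u) \]
vanishes for that bubble, is a subsolution up to acceptable errors, and is negative in the neighboring bubbles. It plays the role of Weinberger's $P$-function. As in the trace identity of \cite{Feldman}, we test against functions of $u$ itself, so that no regularity of $\partial\Omega$ enters. This gives the linearized boundary condition as an inequality, one bubble at a time. The Pohozaev identity then gives the opposite inequality on average, and so equality holds.

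\subsection{Integration by parts identities}
Let $\mu$ be the measure $\theta\,d\sigma$ on $\partial\Omega$. Then
\begin{equation}\label{e.dist}
\Delta u=\mu-f(u)\one_\Omega\quad\hbox{in }\real^N.
\end{equation}
By \eqref{b} and \eqref{c} we have $u\leq C$, $\int|Du|^2=\int uf(u)\leq C$, and $\mu(\real^N)\leq M^2$. Since $1\leq\theta+|\theta^2-1|$, also $\sigma(\partial\Omega)\leq M^2+\delta$.

The tensor $T=(\frac12|Du|^2-F(u)+\frac12)\Id-Du\otimes Du$ is divergence free in $\Omega$. Hence for every $C^1$ vector field $X$,
\begin{equation}\label{e.stress}
\int_\Omega T:DX\,dx=\frac12\int_{\partial\Omega}(1-\theta^2)\,X\cdot\nu\,d\sigma .
\end{equation}

We also use Kato's inequality. Let $z$ and $\phi$ be $C^1$ up to the boundary with bounded Laplacians, with $\phi\geq0$ and $\phi=0$ on $\partial\Omega$. Green's identity for smooth convex approximations of $z_+$ gives
\begin{equation}\label{e.kato}
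-\int_\Omega z_+\Delta\phi\leq\int_{\partial\Omega}z_+|D\phi|\,d\sigma-\int_{\{z>0\}}\phi\,\Delta z .
\end{equation}
Here $z$ only needs to be defined near the support of $\phi$.

There is no uniform gradient bound, and $\Omega$ may have tiny holes anywhere. The next lemma is our substitute.

\begin{lemma}\label{lem: gradient}
There is $\Lambda=\Lambda(N,M)$ with $\int_{\{|Du|>\Lambda\}}|Du|^2\leq C\delta$. Consequently, for any measurable set $E$, any $0<s\leq1$, and any Lipschitz $\zeta$ with $0\leq\zeta\leq1$,
\begin{align}
\int_E|Du|^2&\leq C(|E|+\delta),\label{e.grad}\\
\int\zeta\,d\mu&\leq C\big(s^{-1}+\|D\zeta\|_\infty\big)\big(|\{u<s\}\cap\operatorname{supp}\zeta|+\delta\big).\label{e.flux}
\end{align}
\end{lemma}

\begin{proof}
For a unit vector $p$ let $z=p\cdot Du-A(2-e^{-u})$ and $\phi=1-e^{-u}$. On $\{z>0\}$ we have $|Du|\geq A$. If $A\geq1$ is large, then on this set
\[ \Delta z=-f'(u)\,p\cdot Du+Ae^{-u}(|Du|^2+f(u))\geq0,\qquad -\Delta\phi\geq c|Du|^2 . \]
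So \eref{kato} gives
\[ \int z_+|Du|^2\leq C\int_{\partial\Omega}\theta(\theta-1)_+\,d\sigma\leq C\delta . \]
Summing over the signed coordinate directions $p$ proves the first claim, and \eref{grad} follows. For \eref{flux}, test \eref{dist} with $\zeta(1-u/s)_+$ and use \eref{grad}.
\end{proof}

\subsection{A symmetrization inequality for chords}
Fix a direction and write $x=(s,y)\in\real\times\real^{N-1}$. A \emph{chord} of $u$ at $(y,t)$, with $t>0$, is a component $I=(a,b)$ of $\{s:u(s,y)>t\}$. It is \emph{regular} if $\partial_su(a,y)>0>\partial_su(b,y)$. By Sard's theorem in one variable, for each $y$ and almost every $t$ all the chords are regular.

A regular chord persists for nearby $(y,t)$, and its endpoints are $C^1$ functions of $(y,t)$. Let $m=(a+b)/2$ be the midpoint and set
\[ q=\frac{|\nabla m|^2}{(1+|\nabla a|+|\nabla b|)^{N+2}}, \]
where $\nabla$ is the gradient in $(y,t)$. By implicit differentiation $q$ is a continuous function of the two vectors $Du(a,y)$ and $Du(b,y)$.

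\begin{proposition}\label{prop: chords}
Summing over the chords at $(y,t)$, we have
\[ \int_{\real^{N-1}}\int_0^\infty\sum_I\frac{q_I}{\cosh^2m_I}\,dt\,dy\leq C(N)\,\delta . \]
\end{proposition}

\begin{proof}
Let $\gamma$ be smooth and convex, with $\gamma=0$ near $0$ and $\gamma'=1$ on $[t_0,\infty)$. Then $v=\gamma(u)\in C^2_c(\real^N)$. Put $d\pi=\gamma'(t)\,dt\,dy$.

A point $x$ with $\partial_sv(x)\neq0$ is an endpoint of exactly one chord at height $u(x)$. Let $m(x)$ be its midpoint and set $W=\tanh(m)\,\partial_sv$, with $W=0$ where $\partial_sv=0$. For continuous $\Psi$ the area formula on lines gives
\begin{equation}\label{e.area}
\int\Psi W\,dx=\int\sum_I\tanh(m_I)\big[\Psi(a_I,y)-\Psi(b_I,y)\big]\,d\pi .
\end{equation}
In particular $\int g(u)W=0$ for every continuous $g$. Since $\Delta v-\gamma''(u)(|Du|^2-1)$ is such a function of $u$,
\begin{equation}\label{e.upper}
\int W\Delta v\leq\int\gamma'(u)\gamma''(u)\big||Du|^2-1\big||Du|\,dx .
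\end{equation}

For a lower bound let $K=\one_{B_\e}/|B_\e|$. We have $\int vW=0$, and $\e^{-2}(K*v-v)\to c_N\Delta v$ uniformly as $\e\to0$. For chords $I$ at $(y,t)$ and $J$ at $(y',t')$ set $\ell=(\e^2-|y-y'|^2)_+^{1/2}$ and
\[ \Gamma(I,J)=|J\cap(a_I-\ell,a_I+\ell)|-|J\cap(b_I-\ell,b_I+\ell)| . \]
This is minus the derivative at $\tau=0$ of $|\{(s,s')\in(I+\tau)\times J:|s-s'|<\ell\}|$, so it is antisymmetric in $I$ and $J$. The function $s\mapsto|J\cap(s-\ell,s+\ell)|$ is non-increasing in $|s-m_J|$, so $(m_I-m_J)\Gamma(I,J)\geq0$.

Now use \eref{area} with $\Psi=K*v$ and the layer cake formula for $v$. The resulting double integral converges absolutely, because $v$ is bounded and $\partial_sv\in L^1$. Symmetrizing it,
\[ \int(K*v)W=\frac1{2|B_\e|}\iint\sum_{I,J}(\tanh m_I-\tanh m_J)\,\Gamma(I,J)\,d\pi\,d\pi' . \]
Every term is nonnegative. For a fixed regular chord $I$ we keep only the neighboring chords $J$ with
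\[ |(y',t')-(y,t)|\leq\frac{\e}{2(1+|\nabla a|+|\nabla b|)} . \]
For small $\e$ their endpoints are within $\ell$ of those of $I$, and so $\Gamma(I,J)=2(m_I-m_J)$. Dividing by $\e^2$ and applying Fatou's lemma,
\begin{equation}\label{e.lower}
\int W\Delta v\geq c(N)\int\sum_I\frac{q_I}{\cosh^2m_I}\,\gamma'(t)\,d\pi .
\end{equation}

Finally we let $t_0\to0$. The vector $Du/|Du|$ tends to $-\nu$ uniformly at $\partial\Omega$. This is clear where $\theta>0$. If $\theta$ vanishes at some point, then $f(0)<0$ by Hopf's lemma. At such a point $D^2u=-f(0)\,\nu\otimes\nu$, which gives the same conclusion nearby. Thus the level sets $\{u=t\}$ converge to $\partial\Omega$ in $C^1$. By the co-area formula the right side of \eref{upper} tends to $\delta/2$, and we conclude from \eref{lower}.
\end{proof}

\subsection{Convergence to a sum of bubbles}
Let $k_0=M/|B_{N/M}|$.

\begin{proposition}\label{prop: compact}
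Let $(\Omega_n,u_n,f_n)$ satisfy \eqref{a}--\eqref{c} with $\delta_n\to0$. Along a subsequence $f_n\to f_\infty$ locally uniformly and the following holds. There are $k\leq k_0$ bubbles $V_i^\infty$ for $f_\infty$, of slope $1$, on balls $B_i^\infty=B_{R_i^\infty}(0)$ with $R_i^\infty\geq N/M$, and points $y_{i,n}$, such that
\[ \one_{\Omega_n}-\sum_i\one_{y_{i,n}+B_i^\infty}\to0\ \hbox{ in }L^1,\qquad u_n-\sum_iV_i^\infty(\cdot-y_{i,n})\to0\ \hbox{ in }H^1 . \]
Moreover $\liminf|y_{i,n}-y_{j,n}|\geq R_i^\infty+R_j^\infty$ for $i\neq j$.
\end{proposition}

\begin{proof}
\emph{Step 1: local limits.} Translate each $u_n$ arbitrarily. Along a subsequence $u_n\rightharpoonup v$ in $H^1$, and $\one_{\Omega_n}\to\chi$ in $L^1_{loc}$ since the perimeters are bounded. We have $\chi=1$ almost everywhere on $\{v>0\}$. By Lemma~\ref{lem: gradient}, $|Dv|\leq\Lambda$. So $v$ is continuous and, being integrable, tends to zero at infinity.

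By \eref{flux} the measures $\mu_n$ tend to zero locally in $\{v>0\}$. Hence $-\Delta v=f_\infty(v)$ there. For $\zeta\in C^2_c$,
\[ \int\zeta|Du_n|^2=\int\zeta u_nf_n(u_n)+\frac12\int u_n^2\Delta\zeta . \]
The same identity holds for $v$, by testing with $\zeta(v-s)_+$ and letting $s\to0$. Therefore $u_n\to v$ strongly in $H^1_{loc}$.

\emph{Step 2: $\nabla m=0$ for every regular chord of $v$.} Otherwise $q>0$ for a family of regular chords $(a,b)$ of $v$, with $(y,t)$ in a small box, all containing one point $s_0$. Along a subsequence, for almost every $y$, we have $u_n(\cdot,y)\to v(\cdot,y)$ locally uniformly and $Du_n(\cdot,y)\to Dv(\cdot,y)$ in $L^2_{loc}$.

Fix such a $y$ and let $(a_n,b_n)$ be the chord of $u_n$ at $(y,t)$ containing $s_0$. Then $a_n\to a$ and $b_n\to b$. By the area formula, for a fixed bounded interval $J$,
\[ \int|Du_n-Dv|(a_n(t),y)\,dt\leq\int_J|Du_n-Dv|\,|\partial_su_n|\,ds\to0, \]
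and likewise at $b_n$. So the values of $q$ converge in measure in $t$. Fatou's lemma now contradicts Proposition~\ref{prop: chords}.

\emph{Step 3: symmetry.} Let $O$ be a component of $\{v>0\}$ and take a regular chord in $O$. Denote by $*$ the reflection in its bisecting hyperplane. By Step 2, $v=v^*$ near an endpoint of the chord. Since $|\Delta(v-v^*)|\leq M|v-v^*|$ in $O\cap O^*$, unique continuation gives $v=v^*$ in the component of $O\cap O^*$ containing that endpoint. Both functions vanish on the boundary of this component, so it is all of $O$. Hence $v\one_O$ is symmetric about the hyperplane.

All these hyperplanes contain the barycenter $x_0$ of a fixed nonempty superlevel set of $v\one_O$, and there is one for each direction. Thus $v\one_O=U(|x-x_0|)$. Every regular chord on a line through $x_0$ is centered at $x_0$. So $U$ is non-increasing and $O$ is a ball $B_R(x_0)$. If $U'$ vanished in $(0,R)$ then so would $U''$, and $U$ would be constant by uniqueness for the radial ODE. Hence $U'<0$ on $(0,R)$, and for the same reason $U''(0)<0$.

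\emph{Step 4: slopes.} Let $\alpha_O=-U'(R)\in[0,\Lambda]$. We pass to the limit in \eref{stress} with $X\in C^1_c$, and integrate by parts in each ball. The result is
\[ \int\Big(\chi-\sum_O\alpha_O^2\one_O\Big)\operatorname{div}X=0 . \]
The function in parentheses is constant and integrable, so it vanishes. Therefore $\alpha_O=1$ and $\chi=\sum_O\one_O$. Also $\sigma(\partial O)=\int_Of_\infty(v)\leq M|O|$, so $R\geq N/M$.

\emph{Step 5: collecting the bubbles.} This is the usual concentration-compactness procedure \cite{Lions}. Suppose that the part of $\Omega_n$ outside the balls found so far has measure bounded below. Its perimeter is bounded, so by the relative isoperimetric inequality it has measure at least $c>0$ in some unit cube. These cubes diverge from the earlier balls, and centering at them gives at least one new bubble.

By \eqref{b} the procedure stops with at most $k_0$ bubbles. This proves the first convergence. The second follows from Step 1, using \eref{grad} and $u_n\leq C$ away from the balls.
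\end{proof}

\subsection{The linearized equation}\label{sec: linear}
Suppose that Theorem~\ref{thm: main} is false. Then for each $n$ there is a solution such that, for every family of at most $k_0$ bubbles, the left side of \eref{main} exceeds $n\delta_n$. The empty family shows that $\delta_n\to0$, so Proposition~\ref{prop: compact} applies. Let $U_i^\infty$ be the radial profile of $V_i^\infty$.

We adjust the centers and heights of the bubbles. Fix $r_0<N/(2M)$ so small that every solution of
\begin{equation}\label{e.ode}
w''+\tfrac{N-1}rw'+c(r)w=0,\qquad w(0)=1,\quad w'(0)=0,\quad |c|\leq M,
\end{equation}
satisfies $w\geq1/2$ on $[0,r_0]$. Let $\varphi\in C_c^\infty(B_{r_0})$ be radially non-increasing with integral one.

The function $\varphi*V_i^\infty$ has a strict maximum at the origin. So $\varphi*u_n$ has a critical point $x_i$ with $x_i-y_{i,n}\to0$. Let $U_a$ solve the radial ODE for $f_n$ with $U_a(0)=a$. Difference quotients in $a$ solve \eref{ode}, so there is a unique $a$ with $\int\varphi\,U_a=\varphi*u_n(x_i)$, and $a\to U_i^\infty(0)$. By continuous dependence $U_a\to U_i^\infty$ in $C^2$. For large $n$ it is therefore the profile $U_i$ of a bubble $V_i$, on a ball $B_i=B_{R_i}(x_i)$, with slope $\alpha_i\to1$.

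From now on we drop the index $n$ and pass to subsequences freely. Constants may depend on the limiting bubbles. The letter $t$ denotes a small parameter which is fixed as $n\to\infty$. Terms $o(\cdot)$ may depend on $t$, but constants $C$ do not.

Set $V=\sum V_i$ and $h=u-V$, and let $\eta>0$ be the left side of \eref{main}. Then
\begin{equation}\label{e.setup}
\eta\to0,\qquad\delta=o(\eta),\qquad\int h\,\varphi(\cdot-x_i)=0,\qquad\int h\,D\varphi(\cdot-x_i)=0 .
\end{equation}
Our goal is the contradiction $\eta=o(\eta)$.

We record some simple facts. For $i\neq j$ we have $|B_i\cap B_j|\leq\eta$, and $V_j=o(1)$ uniformly on $B_i$. Since $\Delta u\geq-M$, the mean value inequality gives the first statement below. The second follows from the Sobolev inequality $\|h\|_{L^p}\leq C\eta^{1/2}$ for some $p>2$:
\begin{equation}\label{e.sup}
u\leq V+o(1)\ \hbox{ uniformly},\qquad|\{|h|>s\}|=o(\eta)\ \hbox{ for each }s>0 .
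\end{equation}
Finally, with $\sigma_i$ the surface measure on $\partial B_i$,
\begin{equation}\label{e.heq}
\Delta h=\mu-\sum_i\alpha_i\sigma_i-f(u)\one_\Omega+\sum_if(V_i)\one_{B_i} .
\end{equation}
We may assume that $(\alpha_i-1)/\eta\to\bar\alpha_i$. When working with one bubble we put $x_i=0$ and often omit the index $i$ from $U,R,\alpha$ and their limits.

\begin{lemma}\label{lem: linear}
We have $h/\eta\to H_i$ in $W^{1,1}_{loc}(B_i^\infty)$, where $H=H_i$ is a $C^1$ solution of
\[ \Delta H+f_\infty'(U^\infty)H=0 \]
with mean zero on every sphere centered at the origin. If $g_n\to g$ uniformly with bounded Lipschitz constants, then
\begin{equation}\label{e.lin}
\eta^{-1}\big(g_n(u)-g_n(V)\big)\to g'(U^\infty)H\quad\hbox{in distributions in }B_i^\infty .
\end{equation}
\end{lemma}

\begin{proof}
For compact $E\subset B_i^\infty$, \eref{sup} and \eref{flux} give $\mu(E)+|E\setminus\Omega|=o(\eta)$. By \eref{heq}, both $h/\eta$ and its Laplacian are bounded as measures on $E$. This gives compactness in $W^{1,1}_{loc}$. The limit satisfies $|\Delta H|\leq M|H|$, so it is $C^1$.

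In \eref{lin} we may replace $u$ by $V+\eta H$. The left side becomes $H\int_0^1g_n'(w_\tau)\,d\tau$, where $w_\tau=V+\tau\eta H\to U^\infty$ in $C^1_{loc}$. In distributions,
\[ g_n'(w_\tau)\,\partial_rw_\tau=\partial_r[g_n(w_\tau)]\to\partial_r[g(U^\infty)] . \]
Since $(U^\infty)'\neq0$ away from the origin, $g_n'(w_\tau)\to g'(U^\infty)$ weakly-$*$ in $L^\infty_{loc}$. This proves \eref{lin}, and the choice $g_n=f_n$ gives the equation.

The spherical mean of $H$ is a multiple of a solution of \eref{ode}. It vanishes because $\int H\varphi=0$.
\end{proof}

We write $\Xi=H/(U^\infty)'$ in the punctured ball.

\subsection{A one-sided estimate near the contact line}\label{sec: onesided}
Fix $i$. Let $\rho=U^{-1}$ and $\Theta=-U'\circ\rho$, so that $\Theta(0)=\alpha$. Let $\mathcal A=\{|r-R|<2\varrho\}$, where $\varrho>0$ is small and fixed. By \eref{sup} we have $u\leq C\varrho$ in $\mathcal A$. On this range $\Theta\geq1/2$, and $\Theta$ and $\rho$ are bounded in $C^{1,1}$. In $\Omega\cap\mathcal A$ define
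\[ z=-x\cdot Du-r\big(\Theta(u)+1-\alpha\big), \]
and set $z_+=0$ outside $\Omega$. Note that
\begin{equation}\label{e.zfacts}
z\leq r(\theta-1)\ \hbox{ on }\partial\Omega,\qquad \partial_ru\leq-\tfrac14\ \hbox{ and }\ z\leq C|Du|\ \hbox{ on }\{z>0\}.
\end{equation}
With $h_i=u-V_i$, the computation in Appendix~\ref{sec: computations} shows that on $\{z>0\}$
\begin{equation}\label{e.deltaz}
|\Delta z|\leq
\begin{cases}
C\big(z+|h_i|+|Dh_i|^2+\eta\big)&\hbox{ if }r<R,\\
C|Du|^2&\hbox{ if }r\geq R.
\end{cases}
\end{equation}

\begin{proposition}\label{prop: onesided}
For each small $t>0$,
\[ \int_{\{|r-R|<t\}}z_+\leq Ct^2\eta+o(\eta). \]
\end{proposition}

\begin{proof}
We first dispose of the other bubbles. If $x\in\mathcal A\cap B_j$ with $j\neq i$, and $\varrho$ is small, then
\[ 2x\cdot(x-x_j)=|x|^2+|x-x_j|^2-|x_j|^2<0 . \]
So $\partial_rV\geq0$ in $\mathcal A\cap\{r>R\}$. By \eref{zfacts}, $|Dh|\geq1/4$ on $\{z>0,\ r>R\}$, and therefore
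\begin{equation}\label{e.outside}
\int_{\{z>0,\ r>R\}}|Du|^2\leq C\int|Dh|^2\leq C\eta .
\end{equation}
Since the overlaps have measure at most $\eta$, also $\int_{B_i}(|h_i|+|Dh_i|^2)\leq C\eta$. Setting $Y=\int_{\mathcal A}z_+|Du|$, we find from \eref{deltaz} that
\[ \int_{\{z>0\}}|\Delta z|\leq C(Y+\eta). \]

Let $\zeta$ be a smooth cutoff, supported in $\mathcal A$ and equal to $1$ for $|r-R|\leq\varrho$. For $0<s\leq1$ let $g(u)=u-u^2/(2s)$ for $u\leq s$, and $g(u)=s/2$ for $u\geq s$. Then $0\leq g\leq s$ and $0\leq g'\leq\one_{\{u<s\}}$, and
\[ -\Delta g(u)=s^{-1}|Du|^2\one_{\{u<s\}}+g'(u)f(u). \]
We apply \eref{kato} with $\phi=\zeta g(u)$. The boundary term is at most $C\int\theta(\theta-1)_+\leq C\delta$. Recalling that $|Du|\geq1/4$ on $\{z>0\}$,
\begin{equation}\label{e.key}
\frac1s\int_{\{u<s\}}\zeta z_+|Du|^2\leq C\delta+C\int_{\{u<s\}}(\zeta+|D\zeta|)\,z_+|Du|+Cs(Y+\eta).
\end{equation}
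In particular
\begin{equation}\label{e.key2}
\int_{\{u<s\}}\zeta z_+|Du|\leq Cs(Y+\eta).
\end{equation}

The part of $\mathcal A\cap B_i$ where $u\geq s$ or $\zeta<1$ lies in a compact subset of $B_i^\infty$, by \eref{sup}. There $|z|\leq C(|Dh|+|h|+\eta)$ and $|Du|\leq C+|Dh|$. So by Lemma~\ref{lem: linear} this part contributes at most $C(s)\eta$ to $Y$. Together with \eref{outside} and \eref{key2} this gives
\[ Y\leq Cs(Y+\eta)+C(s)\eta . \]
Choosing one small value of $s$, we conclude that $Y\leq C\eta$.

Now use \eref{key} with $\zeta^2$ in place of $\zeta$, and bound the middle term by \eref{key2}. For all $0<s\leq1$ we get
\[ \int_{\{u<s\}}\zeta^2z_+\leq Cs(\delta+s\eta). \]
Since $u<Ct$ on $\{|r-R|<t\}$ for large $n$, the proposition follows.
\end{proof}

By Lemma~\ref{lem: linear}, $z/\eta$ converges in $L^1_{loc}(B_i^\infty\cap\mathcal A)$ to
\[ Z=-r(U^\infty)'\,\partial_r\Xi+\bar\alpha_i\,r , \]
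and Proposition~\ref{prop: onesided} gives
\begin{equation}\label{e.Z}
\int_{\{R^\infty-t<r<R^\infty\}}Z_+\leq Ct^2 .
\end{equation}
The spherical mean of $Z$ is $\bar\alpha_ir$. Dividing by $t$ and letting $t\to0$, we obtain
\begin{equation}\label{e.sign}
\bar\alpha_i\leq0\quad\hbox{for every }i .
\end{equation}

Integrating $z$ along rays gives a lower bound for $u$ all the way to the contact line. Let $\Xi_t(\omega)=\Xi((R^\infty-t)\omega)$. This is a continuous function on $\sph$ with mean zero.

\begin{lemma}\label{lem: rays}
For each small $t>0$ there is a function $\beta_t$ on $\sph$ with the following properties.
\begin{enumerate}[(i)]
\item $\|\beta_t-\eta\,\Xi_t\|_{L^1(\sph)}\leq Ct\eta+o(\eta)$.
\item Let $|r-R|\leq t$. If $r<R-\beta_t(\omega)$ then $r\omega\in\Omega$. If $r\leq R$ then $(V_i-u)(r\omega)\leq C\beta_t^+(\omega)$.
\item For any measurable $\Sigma\subset\sph$,
\[ \big|\{r\omega:\ \omega\in\Sigma,\ 2u(r\omega)<V_i(r\omega)\}\big|\leq C\int_\Sigma\beta_t^+\,d\omega+o(\eta). \]
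\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=\rho(u)-r$. In $\Omega$ we have $\partial_r\xi=(z/r+1-\alpha)/\Theta(u)$, and outside $\Omega$ we have $\partial_r\xi=-1$. So $\partial_r\xi\leq C(z_++\eta)$. Define
\[ \beta_t(\omega)=\xi((R-t)\omega)+C\int_{R-t}^{R+t}\big(z_+(r\omega)+\eta\big)\,dr . \]
After division by $\eta$ the first term converges to $\Xi_t$ in $L^1(\sph)$, by Lemma~\ref{lem: linear} and the trace theorem. So (i) follows from Proposition~\ref{prop: onesided}.

By construction $\rho(u(r\omega))\leq r+\beta_t(\omega)$ for $|r-R|\leq t$. Since $\rho(0)=R$, this gives (ii).

If $2u<V_i$ at a point with $r\geq R-t$, then $R-r\leq CV_i\leq2C(V_i-u)\leq C\beta_t^+(\omega)$. The points with $r<R-t$ contribute $o(\eta)$ by \eref{sup}. This proves (iii).
\end{proof}

\subsection{Traces and overlaps}
Next we turn these lower bounds on $u$ into two-sided bounds.

\begin{lemma}\label{lem: trace}
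For each $i$ and each small $t>0$,
\begin{align}
\int V_i\,d\mu+\int_{\partial B_i}u\,d\sigma&\leq C\int_{\sph}\beta_t^+\,d\omega+C\|h\|_{L^1}+o(\eta),\label{e.trace}\\
\int_{\{R-t<r<R\}}|h|&\leq Ct\eta+o(\eta).\label{e.layer}
\end{align}
\end{lemma}

\begin{proof}
Test \eref{dist} with $(V_i-2u)_+$, which equals $V_i$ on $\partial\Omega$. By \eref{grad},
\[ \int V_i\,d\mu\leq C\big(|\{2u<V_i\}|+\delta\big), \]
and Lemma~\ref{lem: rays}(iii) bounds the right side. The identity $\int u\,\Delta V_i=\int V_i\,\Delta u$ reads
\[ \alpha_i\int_{\partial B_i}u\,d\sigma=\int V_i\,d\mu+\int_{B_i}\big(uf(V_i)-V_if(u)\one_\Omega\big). \]
The last integrand is $O(|h_i|)$, and $\|h-h_i\|_{L^1(B_i)}=o(\eta)$. This proves \eref{trace}.

Fix one small value $t_0$ of $t$. Then \eref{trace} shows that the mean of $h_i$ over $\partial B_i$ is at most $C\eta$. In $B_i$ we have $\Delta h_i\geq-M|h_i|-M\one_{B_i\setminus\Omega}$. So the mean of $h_i$ over $\partial B_r$ has derivative at least $-C\eta$ for $R/2<r<R$, and it too is at most $C\eta$.

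By Lemma~\ref{lem: rays}, the negative part of $h_i$ has integral at most $C\eta$ over $\partial B_r$ for $R-t_0<r<R$. Hence $\int_{\partial B_r}|h_i|\,d\sigma\leq C\eta$ for these $r$, and \eref{layer} follows.
\end{proof}

The balls could a priori overlap in a set of measure comparable to $\eta$. We now exclude this. In a large overlap $u$ would be positive with few exceptions, and so it could not follow the kink of $V$.

\begin{lemma}\label{lem: overlap}
For $i\neq j$ let $d=(R_i+R_j-|x_i-x_j|)_+$. Then $d^{(N+1)/2}=o(\eta)$.
\end{lemma}

\begin{proof}
We know that $d\to0$, and may assume $d>0$. Let $p$ be the point between $x_i$ and $x_j$ at depth $d/2$ in both balls. There are $\ell=c\sqrt d$ and $s=cd$ such that $\max(V_i,V_j)\geq2s$ on $\overline{B_\ell(p)}$. Therefore
\[ \{u<s\}\cap B_\ell(p)\subset\{2u<V_i\}\cup\{2u<V_j\} . \]
Seen from $x_i$ or $x_j$, the ball $B_\ell(p)$ occupies a set of directions of measure $o(1)$. By Lemma~\ref{lem: rays}(i) and (iii), the set on the left has measure at most $Ct\eta+o(\eta)$ for every $t$. So its measure is $o(\eta)$.

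Let $\zeta$ be a cutoff supported in $B_\ell(p)$, equal to $1$ on $B_{\ell/2}(p)$, with $|D\zeta|\leq C/\ell$. By \eref{flux}, $\int\zeta\,d\mu=o(\eta)/d$. Testing \eref{heq} with $\zeta$,
\[ c\,\ell^{N-1}\leq\alpha_i\int\zeta\,d\sigma_i\leq\frac{o(\eta)}d+C\eta^{1/2}\ell^{N/2-1}+C\ell^N . \]
By Young's inequality $\ell^{N-1}\leq o(\eta)/d+C\eta/\ell$. Multiplying by $d$ proves the lemma.
\end{proof}

\subsection{The estimate in measure}
We can now reach the contradiction.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
\emph{Step 1: the Pohozaev identity.} We claim that
\begin{equation}\label{e.poh}
|\Omega|=\sum_i\alpha_i^2|B_i|+o(\eta).
\end{equation}
Let $\mathcal N$ be the $1$-neighborhood of $\bigcup B_i$. Take a cutoff $\zeta$, bounded in $C^2$, which is $0$ on $\bigcup B_i$ and $1$ outside $\mathcal N$. By \eref{dist},
\[ \int\zeta\,d\mu=\int_\Omega\big(\zeta f(u)+u\Delta\zeta\big)\leq C\eta . \]
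Hence $\int_{\partial\Omega}\zeta\,d\sigma\leq C\eta$. The Sobolev inequality for $\zeta\one_\Omega\in BV$ gives
\[ |\Omega\setminus\mathcal N|\leq C\eta^{N/(N-1)}=o(\eta). \]

We may assume that each $|x_i-x_j|$ is either bounded or divergent. Then there is a vector field $X$, bounded in $C^1$, with $DX=\Id$ on $\mathcal N$. By \eref{stress} and \eref{grad}, $\int_\Omega\operatorname{tr}T=o(\eta)$. Let $G(s)=NF(s)-\frac{N-2}2sf(s)$. Since $\int|Du|^2=\int uf(u)$, this identity and its exact counterpart for $V_i$ read
\[ \tfrac N2|\Omega|=\int G(u)+o(\eta),\qquad\tfrac N2\alpha_i^2|B_i|=\int G(V_i). \]

It remains to compare the right sides. On the overlaps all the $V_j$ are $o(1)$, so $\int G(V)=\sum\int G(V_i)+o(\eta)$. By \eref{sup},
\begin{equation}\label{e.ext}
\int_{\real^N\setminus\bigcup B_i}|h|\leq o(1)\,\big|\Omega\setminus{\textstyle\bigcup}B_i\big|=o(\eta).
\end{equation}
The layers $\{R_i-t<|x-x_i|<R_i\}$ contribute at most $Ct\eta+o(\eta)$ to $\int(G(u)-G(V))$, by \eref{layer}. In the interior of $B_i$ we apply \eref{lin} with a radial cutoff. The limit is zero because $H_i$ has zero spherical means. As $t$ is arbitrary, \eref{poh} follows.

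\emph{Step 2: a lower bound on the volume.} Fix $t$ and let $L$ bound $|\Xi_t|$ for all the bubbles. For the $i$-th bubble set $\tilde\beta=\max(\beta_t,-L\eta)$. Since $\Xi_t$ has mean zero, Lemma~\ref{lem: rays}(i) gives $\int\tilde\beta\,d\omega\leq Ct\eta+o(\eta)$.

By Lemma~\ref{lem: rays}(ii), $\Omega$ contains the points $r\omega$ with $R-t\leq r<R-\tilde\beta(\omega)$. It also contains $B_{R-t}$ up to measure $o(\eta)$. By convexity of $r\mapsto r^N$,
\[ |\Omega\cap B_{R_i+L\eta}(x_i)|\geq|B_i|-R_i^{N-1}\int\tilde\beta\,d\omega-o(\eta)\geq|B_i|-Ct\eta-o(\eta). \]
Two of these enlarged balls meet in a set of measure at most $C(d+2L\eta)^{(N+1)/2}$, which is $o(\eta)$ by Lemma~\ref{lem: overlap}. Summing over $i$, and using that $t$ is arbitrary,
\[ |\Omega|\geq\sum_i|B_i|-o(\eta). \]
Comparing with \eref{poh} gives $\sum\bar\alpha_i|B_i^\infty|\geq0$. By \eref{sign}, $\bar\alpha_i=0$ for every $i$.

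\emph{Step 3: the limits $H_i$ vanish.} In this step we omit the superscript $\infty$. Now $Z=-rU'\partial_r\Xi$ has zero spherical means, so \eref{Z} holds with $|Z|$ in place of $Z_+$.

Let $\psi(r)$ be the coefficient of $\Xi(r\,\cdot)$ along a spherical harmonic of degree $l\geq1$. The equations for $H$ and $U'$ give
\[ \big(r^{N-1}U'^2\psi'\big)'=(l-1)(l+N-1)\,r^{N-3}U'^2\psi . \]
This ODE is regular at $r=R$, and $\int_{R-t}^R|\psi'|\leq Ct^2$. Hence $\psi'(R)=0$.

Since $H$ is $C^1$ and $U''(0)\neq0$, we have $r^{N-1}U'^2\psi\psi'=O(r^N)$ at the origin. Multiplying the ODE by $\psi$ and integrating over $(0,R)$, we find that $\psi$ is constant, and is zero if $l\geq2$. Thus $H=U'(r)\,b\cdot\omega$ for some $b\in\real^N$. The condition $\int HD\varphi=0$ from \eref{setup} forces $b=0$.

\emph{Step 4: conclusion.} We show that each term of $\eta$ is $o(\eta)$. For $|\alpha_i-1|$ this was Step 2. For $\|h\|_{L^1}$ it follows from $H_i=0$, \eref{layer} and \eref{ext}.

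Since $\Xi=0$, we have $\int\beta_t^+\leq Ct\eta+o(\eta)$ for every $t$. So Lemma~\ref{lem: rays}(iii) gives $|B_i\setminus\Omega|=o(\eta)$. By Lemma~\ref{lem: overlap} and \eref{poh},
\[ \Big\|\one_\Omega-\sum_i\one_{B_i}\Big\|_{L^1}\leq2\sum_i|B_i\setminus\Omega|+2\sum_{i<j}|B_i\cap B_j|+|\Omega|-\sum_i|B_i|=o(\eta). \]
Finally, test \eref{heq} with $h$. We have $h=-V$ on $\partial\Omega$ and $h\leq u$ everywhere, so by \eref{trace},
\[ \int|Dh|^2\leq\sum_i\Big(\int V_i\,d\mu+\alpha_i\int_{\partial B_i}u\,d\sigma\Big)+C\|h\|_{L^1}=o(\eta). \]
Therefore $\eta=o(\eta)$, which is the desired contradiction.
\end{proof}

\subsection{The uniform estimate for regular boundary}
With regularity, a barrier upgrades the estimate in measure to a uniform one.

\begin{proof}[Proof of Corollary~\ref{cor: uniform}]
The diameter, the perimeter and $\|u\|_{C^{2,\tau}}$ are bounded. So it suffices to prove the estimate along a subsequence of any sequence with $\e=\|\theta-1\|_{L^\infty}\to0$.

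After translation the domains converge in $C^2$ to a connected $C^2$ domain. By Proposition~\ref{prop: compact} it is a ball. Theorem~\ref{thm: main} then gives a single bubble, which we center at the origin, with errors at most $C\e$. Extend its profile $U$ past its radius $R_0$ by the ODE. Then $w=u-U$ tends to zero in $C^1(\overline\Omega)$, and $|\Delta w|\leq M|w|$.

On $\partial\Omega$ we have $|r-R_0|\leq C|w|$. The vector $p=Du+DU$ points into $\Omega$, and
\[ |p\cdot Dw|=|\theta^2-U'^2|\leq C(\e+|w|). \]
For small fixed $t$ consider $\psi=3-u/t-u^2/t^2\in[1,3]$ on $\{u\leq t\}$. It satisfies $\Delta\psi\leq-1/(4t^2)$, and $p\cdot D\psi\leq-1/t$ on $\partial\Omega$.

Let $m$ be the maximum of $|w|/\psi$ on $\overline\Omega\cap\{u\leq t\}$, and suppose $m>0$. At an interior maximum we would have $m/(4t^2)\leq3Mm$, which is false for small $t$. At a maximum on $\partial\Omega$ we have $m/t\leq C(\e+3m)$, so $m\leq C\e$. At a maximum on $\{u=t\}$, interior estimates and the $L^1$ bound give $m\leq C\e$. Hence $|r-R_0|\leq C\e$ on $\partial\Omega$.
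\end{proof}

\section{Convergence to equilibrium under gravity}\label{sec: dynamic}
We return to problem \eref{P}. Since $u_t=\theta\,\mathcal V_n$ on $\partial\Omega_t$ and $\int u_t=0$,
\[ \frac d{dt}\mathcal J=2\lambda\int u_t+\int_{\partial\Omega_t}\big(-2\theta u_t+(\theta^2+1)\mathcal V_n\big)\,d\sigma=-\int_{\partial\Omega_t}(\theta^2-1)^2\,d\sigma=:-\mathcal D . \]
Also $\mathcal J=\lambda\Vol+|\Omega_t|$, so $\lambda$ and $|\Omega_t|$ stay bounded. In this section constants depend on $N$, $\kappa$, $\Vol$ and $\mathcal J(\Omega_0)$.

Let $w_R$ solve $-\Delta w_R+\kappa w_R=1$ in $B_R$ with zero boundary values. Put $s(R)=|w_R'(R)|$ and $\mathcal T(R)=\int w_R$. In Appendix~\ref{sec: computations} we check that $s$ and $\mathcal T/s$ have positive derivatives. The steady state with $k$ drops is determined by $k\mathcal T(r_k)/s(r_k)=\Vol$ and $\lambda=1/s(r_k)$. We call its energy $\mathcal J_k$.

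\begin{proof}[Proof of Theorem~\ref{thm: dynamic}]
By the maximum principle $0<u<\lambda/\kappa$. So Theorem~\ref{thm: main} applies at each time, with $f(u)=\lambda-\kappa u$ truncated to the range $[0,\lambda]$. The bubbles are translates of $\lambda w_{R_i}$.

When $\delta$ is small we have $k\geq1$, the radii lie in a compact subset of $(0,\infty)$, and
\[ \lambda s(R_i)=1+O(\delta),\qquad\lambda\sum_i\mathcal T(R_i)=\Vol+O(\delta). \]
The first relation gives $R_i=R_1+O(\delta)$. The second then gives $R_1=r_k+O(\delta)$.

Since $\delta^2\leq\sigma(\partial\Omega_t)\mathcal D\leq(C+\delta)\mathcal D$, it follows at all times that
\begin{equation}\label{e.dyn}
d(\Omega_t)^2+\min_{1\leq k\leq C}|\mathcal J-\mathcal J_k|^2\leq C\min(1,\delta^2)\leq C\mathcal D .
\end{equation}
Integrating in time proves the first claim. It also shows that $\mathcal J$ decreases to one of the finitely many values $\mathcal J_k$.

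For large $t$ the difference $E=\mathcal J-\mathcal J_k$ realizes the minimum in \eref{dyn}. Hence $E'\leq-cE^2$ and $E=O(1/t)$. Since $\delta\leq C(\mathcal D^{1/2}+\mathcal D)$, we get $\int_t^{t+1}\delta=O(t^{-1/2})$. So $d(\Omega_{t'})=O(t^{-1/2})$ for some $t'\in[t,t+1]$. Finally $|\Omega_t\Delta\Omega_{t'}|\leq\int_t^{t'}\delta$, and the second claim follows.
\end{proof}

\appendix
\section{Computations}\label{sec: computations}
We first verify \eref{deltaz}. Write $z=z_0+(\alpha-1)r$ with $z_0=-x\cdot Du-r\Theta(u)$. For any solution of $-\Delta u=f(u)$ we have, almost everywhere on $\{Du\neq0\}$,
\[ \Delta z_0=\mathcal E(r,u,\partial_ru,|Du|^2), \]
where
\[ \mathcal E(r,s,p,q)=2f(s)+rf'(s)p-\tfrac{N-1}r\Theta(s)-2\Theta'(s)p-r\Theta''(s)q+r\Theta'(s)f(s). \]
On $\{z>0\}$ we have $|Du|\geq1/4$, so $|\Delta z|\leq C|Du|^2$. This is the second case of \eref{deltaz}.

For the first case, note that $z_0\equiv0$ when $u=U$. Hence $\mathcal E(\rho(s),s,-\Theta(s),\Theta(s)^2)=0$ for almost every $s$. The function $\mathcal E$ is affine in $(p,q)$ with bounded coefficients, and smooth in $r$. Therefore
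\[ |\Delta z_0|\leq C\Big(|r-\rho(u)|+|\partial_ru+\Theta(u)|+\big||Du|^2-\Theta(u)^2\big|\Big). \]
For $r<R$ we have $|r-\rho(u)|\leq C|h_i|$ and $\partial_ru+\Theta(u)=-z_0/r$. The tangential gradient of $u$ is bounded by $|Dh_i|$, so
\[ \big||Du|^2-\Theta(u)^2\big|\leq C(|z_0|+z_0^2)+|Dh_i|^2 . \]
Since $|z_0|\leq C(|Dh_i|+|h_i|)$, $h_i$ is bounded, and $|\alpha-1|\leq\eta$, we obtain \eref{deltaz}.

\medskip

We continue with the radial drops under gravity. Let $I$ be the radial solution of $\Delta I=\kappa I$ with $I(0)=1$. Then $\kappa w_R=1-I(r)/I(R)$ and $s=I'/(\kappa I)$. This gives
\[ s'=1-\tfrac{N-1}Rs-\kappa s^2,\qquad s=\tfrac RN-\tfrac{\kappa R^3}{N^2(N+2)}+O(R^5)\ \hbox{ as }R\to0 . \]
At a first zero of $s'$ we would have $s''=(N-1)s/R^2>0$, which is impossible. So $s'>0$.

The ratio $q=s/R$ solves $Rq'=1-Nq-\kappa R^2q^2$ and is initially decreasing. At a first zero of $q'$ we would have $q''=-2\kappa q^2<0$, which is also impossible. So $Rs'<s$.

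From $\kappa\mathcal T=|B_R|-\sigma(\partial B_R)s$ we get $\mathcal T'=\sigma(\partial B_R)s^2$, and hence $\mathcal T\leq|B_R|s^2$. Therefore
\[ \Big(\frac{\mathcal T}s\Big)'=\sigma(\partial B_R)\,s-\frac{\mathcal Ts'}{s^2}\geq\frac{N-1}N\,\sigma(\partial B_R)\,s>0 . \]
Thus $\mathcal T/s$ increases from $0$ to $\infty$, and $r_k$ exists and is unique.

\end{document}
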